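\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem*{hypA}{Hypothesis A}
\newtheorem*{hypB}{Hypothesis B}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\fpr}{\mathrm{fpr}}
\newcommand{\FF}{\mathbb F}
\newcommand{\bT}{\mathbf T}
\newcommand{\tS}{\widetilde S}

\begin{document}
\title[Reductive groups and character degrees]
{Recognizing finite reductive groups and almost simple groups of Lie type by their character degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

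\begin{abstract}
Let $\cd(G)$ be the set of irreducible character degrees of a finite
group $G$. We give an arithmetic condition on $\cd(G)$ that holds if
and only if $G$ is, up to bounded index, a central product of an
abelian group and boundedly many quasisimple groups of Lie type of
bounded rank. We deduce a form of Huppert's conjecture for all
connected reductive groups over large finite fields. We also show that
for all but finitely many simple groups $S$ of Lie type, a group with
the same degree set as an almost simple or quasisimple group associated
with $S$ has a normal subgroup that is a perfect central extension
of $S$.
\end{abstract}

\maketitle

\section{Statement of the results}

For a finite group $G$, write $\cd(G)$ for the set of degrees of its
irreducible complex characters and $b(G)$ for the largest of them.
Huppert~\cite{Huppert} conjectured that if $\cd(G)=\cd(H)$ with $H$
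nonabelian simple, then $G$ is the direct product of $H$ and an abelian
group. This has been proved for the alternating groups~\cite{BTZ}, for
the sporadic and exceptional groups (see~\cite{TV}), and for some
classical groups of small rank. Among these are the groups $\PSL_4(q)$
with $q\geq13$, treated by Nguyen, Tong-Viet and Wakefield~\cite{NTW}.
Extensions of the conjecture have been proposed for quasisimple
groups~\cite{HMTW} and for almost simple groups of Lie type~\cite{SI}.

Two of these statements recently turned out to ask for too much. Wang
and Zheng~\cite{WZ} (see \cite[\S3]{BY}) found a group $\PSL_4(5).2$
with the same degrees as $\PSL_4(5)$. Bian and Yang~\cite{BY} refuted
the almost simple version, with arbitrarily large socles. In these
examples only the outer automorphisms change. They leave open the
question behind the conjectures: does $\cd(G)$ detect that $G$ is made
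of groups of Lie type, and does it say which ones?

Our first answer needs no comparison group $H$. Call a finite set $X$ of
positive integers \emph{$t$-reductive} if $|X|\leq t$ and, for any two
primes $r$ and $s$, there is $e\in X$ with
\[
e\geq (\max X)/t,\qquad e_r\leq t,\qquad e_s\leq t.
\]
Here $e_r$ is the $r$-part of $e$.

\begin{theorem}\label{main1}
For every $t$ there is a constant $C$ with the following property. If
$\cd(G)$ is $t$-reductive, then $G$ has a normal subgroup of index at
most $C$ that is a central product of an abelian group and at most $C$
quasisimple groups of Lie type of rank at most $C$. Conversely, if $G$
has such a subgroup, then $\cd(G)$ is $t$-reductive for some $t$
depending only on $C$.
\end{theorem}

The factors may have different characteristics. One prime in place of
two would not suffice, since for odd primes $p$ there is a solvable
group $p^{1+2}\rtimes C_{p+1}$ with degrees $1,p,p+1$.

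Theorem~\ref{main1} leads to a version of Huppert's conjecture for all
finite reductive groups.

\begin{theorem}\label{main2}
For every $n$ there is $q_0$ with the following property. Let $H$ be
the group of $\FF_q$-points of a connected reductive group of
semisimple rank at most $n$, where $q\geq q_0$. If $\cd(G)=\cd(H)$,
then $G'$ is a central product of quasisimple groups. Moreover $G$ and
$H$ have the same nonabelian composition factors, with multiplicities,
up to possible exchanges of $\Omega_{2m+1}(q^a)$ and $\PSp_{2m}(q^a)$.
\end{theorem}

When there is a single simple factor we need no restriction on the rank
or the field, and we allow arbitrary outer automorphisms.

\begin{theorem}\label{main3}
The following holds for all but finitely many simple groups $S$ of Lie
type. Let $H$ be a finite group with a quasisimple normal subgroup $L$
such that $L/Z(L)\cong S$ and $C_H(L)$ is abelian. If $\cd(G)=\cd(H)$,
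then $G$ has a quasisimple normal subgroup $D$ with
\[
D/Z(D)\cong S\qquad\text{and}\qquad \cd(G/D)=\cd(H/L).
\]
\end{theorem}

This covers almost simple groups, quasisimple groups, and the full
linear, unitary and orthogonal groups. The existence of $D$ with
$D/Z(D)\cong S$ is also stable under perturbation. Its proof needs only
that the two degree sets agree up to rational factors with numerator
and denominator at most $\exp((\log|S|)^{1/5})$.

Our proofs use the classification of finite simple groups and do not
give explicit constants. We do not know whether the exchanges allowed
in Theorem~\ref{main2} occur.

We descend a chief series, as in Huppert's method \cite{Huppert,NTW}.
In place of lists of maximal subgroups, we show that any unwanted chief
factor produces a degree larger than $b(G)$. Sections~\ref{prelim}
and~\ref{lie} contain the tools. In Section~\ref{perfect} we pass to a
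normal subgroup $G_0$ of small index whose derived subgroup $D$ is
perfect. Sections~\ref{nonab} and~\ref{ab} show that $D$ is a central
product of quasisimple groups. Section~\ref{ident} identifies the
factors, and Section~\ref{final} completes the proofs.

\begin{notation}
We follow \cite{Isaacs}. The stabilizer of a character $\theta$ in $X$
is $X_\theta$, the class number of $X$ is $k(X)$, and
$\beta(X)=(|X|/k(X))^{1/2}$. A finite group is \emph{semisimple} if it
is a central product of quasisimple groups. We write $\Phi_d$ for the
$d$th cyclotomic polynomial. For $d\geq3$, $\Phi_d^*(q)$ is the part of
$\Phi_d(q)$ made up of primitive prime divisors, so that
$\Phi_d^*(q)\geq q^{\varphi(d)}/4d$. The letters $c$ and $C$ denote
positive constants that may change from line to line.
\end{notation}

\section{Preliminaries}\label{prelim}

\begin{lemma}[{\cite[Theorem 8]{CHMN}, \cite[Theorem 1.41]{FGT}}]\label{abelian}
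Every finite group $X$ has a characteristic abelian subgroup of index
at most $b(X)^{16}$.
\end{lemma}

\begin{lemma}\label{beta}
Let $K\unlhd X$ and $\theta\in\Irr(K)$. Some $\chi\in\Irr(X|\theta)$
satisfies
\[
\chi(1)/\theta(1)\geq|X:X_\theta|\,\beta(X_\theta/K)\geq\beta(X/K).
\]
\end{lemma}

\begin{proof}
A twisted group algebra of $Y=X_\theta/K$ has at most $k(Y)$ simple
modules, so one of them has dimension at least $\beta(Y)$. Clifford
theory gives the first inequality. The second holds because $|Y|k(Y)$
counts the commuting pairs in $Y$, and so is at most $|X/K|k(X/K)$.
\end{proof}

The next lemma is a quantitative form of the first step of Huppert's
method.

\begin{lemma}\label{solv}
Suppose that $X'\neq X''$. Then there are a prime $r$ and
$1<f\in\cd(X)$ such that
\[
f/(f,\chi(1)^2)\leq b(X)/\chi(1)
\quad\text{for all }\chi\in\Irr(X)\text{ with }\chi(1)_r^2\leq f.
\]
\end{lemma}

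\begin{proof}
Let $X/K$ be a minimal nonabelian solvable quotient. By
\cite[Lemma 12.3]{Isaacs} it is an $r$-group, or a Frobenius group
whose kernel $F/K$ is an elementary abelian $r$-group.

In the Frobenius case put $f=|X:F|<|F:K|$, and let $\psi\in\Irr(F)$ lie
under $\chi$. Then $|F:K|\nmid\psi(1)^2$, so $f\psi(1)\in\cd(X)$ by
\cite[Theorem 12.4]{Isaacs}. As $\chi(1)/\psi(1)$ divides
$(f,\chi(1))$, we are done.

In the other case let $f=\tau(1)$ for a nonlinear $\tau\in\Irr(X/K)$.
Write $\chi=\xi^X$, where $\xi\in\Irr(I)$, $I=X_\theta$ and
$\xi_K=e\theta$ with $\theta\in\Irr(K)$. Then $|X:I|e\leq\chi(1)_r$.
Let $\tau_0$ be an irreducible constituent of $\tau_I$, and $\xi'$ one
of $\xi\tau_0$, say $\xi'_K=e'\theta$. Now $\tau_0$ occurs in the
$K$-fixed part of $\xi'\bar\xi$, which has dimension $ee'$. Hence
$ee'\geq\tau_0(1)\geq f/|X:I|$. The irreducible character $(\xi')^X$
therefore has degree $\chi(1)e'/e\geq\chi(1)f/\chi(1)_r^2$.
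\end{proof}

\begin{lemma}\label{split}
Let $V$ be an elementary abelian normal subgroup of $X$. Let $R$ and
$L$ be subgroups containing $V$ with $[R,L]\leq V$. If the $L$-module
$V$ has no trivial composition factor, then each $\lambda\in\Irr(V)$
extends to $R_\lambda$.
\end{lemma}

\begin{proof}
The class of the extension $R$ in $H^2(R/V,V)$ is fixed by $L$. As an
$L$-module, this cohomology group is a subquotient of a direct sum of
copies of $V$. So the class is zero and $R$ splits over $V$.
\end{proof}

\begin{lemma}\label{few}
Let $|\cd(X)|\leq t$, and let $T^m$ be a chief factor of $X$ with $T$
nonabelian simple. Then $m$ is bounded in terms of $t$, and $T$ has
bounded order or is of Lie type of bounded rank.
\end{lemma}

\begin{proof}
We may assume $T^m\leq X\leq\Aut(T)\wr S_m$. Some nonlinear
$\theta\in\Irr(T)$ extends to $\Aut(T)$ \cite{BCLP}. Then
$\theta^{\otimes j}\otimes1^{\otimes(m-j)}$ extends to its stabilizer
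in the wreath product. So $X$ has a degree between $\theta(1)^j$ and
$(m\theta(1))^j$ for each $j\leq m$. These intervals are disjoint when
$j$ runs over the powers of $\lfloor2+\log_2m\rfloor$, and this
bounds $m$.

Similarly, suppose that $\psi\in\Irr(T)$ extends to its stabilizer in
$\Aut(T)$, and that this stabilizer has index at most $3$. Then
$a\psi(1)\in\cd(X)$ for some integer $a\leq3m$. This applies to the
characters of alternating groups labelled by non-self-conjugate
partitions, and to the unipotent characters of classical groups
\cite[Theorems 2.4 and 2.5]{Malle}. The number of their distinct
degrees tends to infinity with the degree or the rank.
\end{proof}

Each theorem is proved by taking a sequence of counterexamples. We fix
a nonprincipal ultrafilter on the index set and suppress the index. All
groups, characters and primes may depend on it, but constants may not.
An assertion is said to hold if it holds on a set in the ultrafilter.
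In particular, a bounded integer is constant. We work under one of two
hypotheses, each with its own meaning of \emph{small}.

\begin{hypA}
The set $\cd(G)$ is $t$-reductive for a constant $t$. A positive number
is \emph{small} if it is bounded.
\end{hypA}

\begin{hypB}
The group $L$ is quasisimple, $S=L/Z(L)$ is of Lie type with
$|S|\to\infty$, and $\cd(G)\sim\cd(L)$. A positive number $u$ is
\emph{small} if $\log u\leq C(\log|S|)^{1/5}$ for some constant $C$.
\end{hypB}

Here $a\sim b$ means that $a/b$ is a quotient of small integers. For
sets, it means that each member of either set is $\sim$ a member of the
other. \emph{Large} means not small. Products of two small numbers are
small, and a large number exceeds every small one.

\section{Character degrees of groups of Lie type}\label{lie}

Let $S$ be a simple group of Lie type in characteristic $p$, of order
large enough that its Schur cover is $\tS=\mathbf G^F$ with $\mathbf G$
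simply connected. Let $n$ be the rank of $\mathbf G$ and $N$ its number
of positive roots. Define $q$ by $Q:=|S|_p=q^N$. Thus $q$ is irrational
for Suzuki and Ree groups. We use the following estimates, in which $C$
is absolute \cite{LS,LMT,FG}:
\begin{equation}\label{est}
\begin{gathered}
q^n/C\leq e\leq CnQ\quad\text{for }1\neq e\in\cd(\tS),\\
q^n/(n+1)\leq k(S)\leq Cq^n,\qquad \beta(S)\geq Q/Cn.
\end{gathered}
\end{equation}
Also, $S$ has a nontrivial degree at most $q^{Cn}$, and
$|\Out(S)|\leq C\log|S|$. For a prime $r\neq p$, a Sylow $r$-subgroup
normalizes a maximal torus, so $|S|_r\leq(Cq)^n$.

We recall some consequences of Lusztig's theory \cite{Carter,GM}. Fix
the type of $S$. Each degree of $\tS$ has the form $\gamma P(q)$, where
the constant $\gamma$ and the monic polynomial $P$ come from finite
sets. Here $\gamma^2$ is rational, $\deg P\leq N$, and $P$ divides the
order polynomial. So the nonzero roots of $P$ are roots of unity. Only
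for the trivial and Steinberg characters is $P$ a monomial
(see~\cite{MZ}). The $P$ with $P(0)\neq0$ and $\deg P=N$ are exactly
\[
P_{\bT}(q)=|\tS|_{p'}/|\bT^F|,
\]
where $\bT$ runs over the $F$-stable maximal tori. For large $q$ each
$P_{\bT}(q)$ is a degree of $S$ itself. The greatest common divisor of
these degrees divides the order of the Weyl group, by the remark on
Sylow subgroups.

Let $h$ be the largest order of a root of unity at which the order
polynomial vanishes. Let $\bT_0$ be a maximally split torus. The order
polynomial has a simple zero at $e^{2\pi i/h}$, and the (twisted)
Coxeter torus $\bT_c$ is the only class of maximal tori whose order
vanishes there. See Table~\ref{tori}.

\begin{lemma}\label{gain}
There is an absolute $c>0$ such that, for $|S|$ sufficiently large,
every proper subgroup $K$ of $S$ satisfies
$|S:K|\beta(K)\geq q^{c\sqrt n}\beta(S)$.
\end{lemma}

\begin{proof}
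Let $\fpr(x)$ be the proportion of cosets of $K$ fixed by $x$.
Averaging the number of commuting pairs over the conjugates of $K$
gives
\[
|K|k(K)\leq\sum_{x\in S}|C_S(x)|\,\fpr(x).
\]
So it suffices to show that the average of $\fpr$ over the conjugacy
classes of $S$ is at most $q^{-c\sqrt n}$. We have
$\fpr(x)\leq Cq^{-n}+\max_{\chi\neq1}|\chi(x)|/\chi(1)$. We apply the
character bounds of Larsen and Tiep \cite[Theorem A and \S5]{LT}. For
bounded $n$ they give $\fpr(x)\leq q^{-c}$ for all $x\neq1$, which is
enough.

For large $n$ they give $|\chi(x)|/\chi(1)\leq\chi(1)^{-cs/n}$, and so
$\fpr(x)\leq Cq^{-cs}$. Here $s$ is the codimension of the largest
eigenspace of $x$ on the natural module. Suppose that
$s\leq\delta\sqrt n$. Then $x$ stabilizes a subspace of dimension at
most $2s$ and acts as a scalar on a complement. When there is a form,
the decomposition can be taken to be orthogonal. Such elements lie in
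at most $q^{C\delta^2n}$ classes. Choose $\delta$ with
$C\delta^2\leq1/2$ and use $k(S)\geq q^n/(n+1)$.
\end{proof}

\begin{lemma}\label{index}
Let $S$ have fixed type and let $q\to\infty$. There is a prime
$s\neq p$ such that $|S:K|_p|S:K|_s$ is unbounded for every proper
subgroup $K$.
\end{lemma}

\begin{proof}
Choose $s$ with $\Phi_h(q)_s$ unbounded. The index of a proper
parabolic subgroup is divisible by $\Phi_h(q)$. So we may assume that
$K$ is maximal and, by the Borel--Tits theorem, that $O_p(K)=1$.
Suppose that $|S:K|_p$ is bounded. By \cite[Theorem 0.2]{LP}, $K$ has a
section $U$ with $|U|_p\geq Q/C$ that is a direct product of simple
groups of Lie type in characteristic $p$. The order formulas show that
$|U|/|U|_p^2\to\infty$. As $|S|\leq CQ^2q^n$, we get $|S:K|=o(q^n)$,
contrary to~\eqref{est}.
\end{proof}

Under Hypothesis B, call $e\in\cd(S)$ a \emph{top $p'$-degree} if
$p\nmid e$ and $Q/e$ is small.

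\begin{lemma}\label{top}
Assume Hypothesis B.
\begin{enumerate}
\item[(i)] Every degree of $\tS$ other than $1$ and $Q$ has large
$p'$-part.
\item[(ii)] If $f\sim f_0$ with $1\neq f_0\in\cd(\tS)$, then
$f/(f,e^2)$ is large for some top $p'$-degree $e$.
\item[(iii)] For each prime $r\neq p$ there is a top $p'$-degree $e$
with $e_r^3\leq Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded $n$, all three parts follow from the facts on degree
polynomials, using the degrees $P_{\bT}(q)$. So let $n\to\infty$. For
$d\geq n/3$ the number $\Phi_d^*(q)$ is large, odd, and prime to the
other cyclotomic factors of $|\tS|$. Also $|S|_r^3\leq Q$. It therefore
suffices to prove two claims.

\smallskip
\emph{Claim 1. If $\chi\in\Irr(\tS)$ is neither trivial nor Steinberg,
its degree polynomial has a factor $\Phi_d$ with $d\geq n/3$.} Then
$\Phi_d^*(q)$ divides $\chi(1)$ up to a factor at most $n+1$.

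Suppose that $\chi$ lies in the Lusztig series of $s\neq1$ in the dual
group $\mathbf G^*$. We find $\Phi_d$ in the index of the connected
centralizer $\mathbf C$ of $s$. In type $A_n^\epsilon$, if
$\Phi_{n+1}(\epsilon q)$ divides the order of $\mathbf C$, then
$\mathbf C$ comes from a single linear or unitary group over a proper
extension field. Its order then lacks $\Phi_n(\epsilon q)$. In the
other types, suppose that $\Phi_{2n-2}\Phi_{2n-4}$ divides the order of
$\mathbf C$. Then $\mathbf C$ has a symplectic or orthogonal factor
over $\FF_q$ of rank at least $n-1$, and its index is divisible by
$\Phi_n$ or $\Phi_{2n}$.

Now let $\chi$ be unipotent with no such factor. We use the hook
formulas \cite[\S\S4.3, 4.4]{GM}. In type $A_n^\epsilon$ the partition
of $\chi$ has hooks of lengths $n+1$ and $n$, so it is a row or a
column.

In the other types, view the symbol of $\chi$ as beads on two runners
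indexed by $\mathbb Z$, with all sufficiently negative positions
occupied. A hook (cohook) of length $l$ is a bead together with a gap
$l$ places lower on the same (other) runner. Moving the bead into the
gap lowers the rank by $l$. Up to a monomial, the degree polynomial is
\[
|\tS|_{p'}\Big/\Big(\prod_{\rm hooks}(q^l-1)\prod_{\rm cohooks}(q^l+1)\Big).
\]
So there are cohooks of lengths $n-1$ and $n-2$. By the first, the
symbol arises from one of finitely many symbols of rank $1$ by moving a
bead from some position $g$ to $z=g+n-1$. By the second, $z\geq n-C$ or
$g\leq C-n$. Reversing the runners and exchanging beads with gaps
preserves all lengths and swaps the trivial and Steinberg symbols. So
we may assume $z\geq n-C$.

Translate the lowest gap to $0$. Then $z=n+O(1)$, and the other beads
in nonnegative positions have bounded positions $y$. Up to factors of
bounded degree and a monomial, the degree polynomial is
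\[
|\tS|_{p'}\prod_y(q^{z-y}\mp1)\Big/\prod_{i=1}^z(q^{2i}-1).
\]
Each binomial $q^i\pm1$ with $i=n+O(1)$ has a factor $\Phi_{2i}$ or
$\Phi_i$ that divides no other such binomial. So these binomials must
cancel formally. At most one $y$ is $0$, and this forces $z=n$. It
follows that there is no $y$ in types $B_n$ and $C_n$, and only $y=0$
in types $D_n^\pm$. These are the symbols of the trivial character.

\smallskip
\emph{Claim 2. If $d\geq n/3$ and $\Phi_d$ divides the order
polynomial, some top $p'$-degree is prime to $\Phi_d^*(q)$.}

Choose a maximal torus $\bT$ of $\mathbf G^*$ containing a Sylow
$\Phi_d$-torus. We can arrange that its (signed) cycle type consists of
cycles of length at least $n/6$ and at most one more cycle, of length
$a$ say. If a root $\alpha$ involves a cycle of length $l$, then
$|\alpha(\bT^F)|\geq(q^{l/2}-1)/2$. The intersection of $\bT^F$ with
$(\mathbf G^{*F})'$ has index at most $n+1$ in $\bT^F$, and there are
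at most $2n^2$ roots. So this intersection contains an $s$ with
$\alpha(s)\neq1$ for all $\alpha$ that involve a cycle with
$q^l\geq n^8$.

Hence $s$ is regular, or else $q^a<n^8$ and at most $a^2$ positive
roots are trivial on $s$. A semisimple character attached to $s$ is
trivial on $Z(\tS)$. Its degree
$e=|\mathbf G^{*F}:C_{\mathbf G^{*F}}(s)|_{p'}$ is prime to
$\Phi_d^*(q)$, and $\log(Q/e)\leq C\log^2n$.
\end{proof}

\section{A quasi-perfect subgroup of small index}\label{perfect}

In this and the next two sections we assume Hypothesis A or B.

\begin{proposition}\label{G0}
There is $G_0\unlhd G$ of small index such that all nonlinear degrees
of $G_0$ are large and $D=G_0'$ is perfect.
\end{proposition}

\begin{proof}
Under either hypothesis there is a small $u$ such that every degree of
$G$ is at most $u$ or is large. The irreducible characters of degree at
most $u$ are thus closed under taking constituents of products. So they
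form $\Irr(G/K)$ for some $K\unlhd G$. By Lemma~\ref{abelian}, $G/K$
has an abelian normal subgroup $G_0/K$ of small index. An irreducible
character of $G_0$ of small degree lies under one of $G/K$, so it is
linear. Also $G_0$ satisfies the same hypothesis as $G$, possibly with
a larger $t$.

Suppose that $G_0'\neq G_0''$, and take $r$ and $f$ from
Lemma~\ref{solv}. Then $f$ is large. Under Hypothesis A, apply that
lemma to the degree provided for a pair $r,s$. We get $f_s\leq t^3$ for
every prime $s$, so $f$ is bounded, a contradiction.

Under Hypothesis B, $b(G_0)/Q$ is small by~\eqref{est}. If $r=p$, take
$\chi(1)\sim e$ with $e$ as in Lemma~\ref{top}(ii); this contradicts
Lemma~\ref{solv}. If $r\neq p$, taking $\chi(1)\sim Q$ shows that $f$
has small $p'$-part. So $f\sim Q$ by Lemma~\ref{top}(i). Now take
$\chi(1)\sim e$ with $e$ as in Lemma~\ref{top}(iii). Then
$\chi(1)_r^2\leq f$ and $(f,\chi(1)^2)$ is small, again contradicting
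Lemma~\ref{solv}.
\end{proof}

Let $M$ be the smallest normal subgroup of $D$ with $D/M$ semisimple.
It is normal in $G$. Our aim is to show that $M=1$.

\section{The nonabelian chief factors}\label{nonab}

\begin{lemma}\label{topA}
Under Hypothesis A, $D/M$ has boundedly many components. Each is of Lie
type, of bounded rank and unbounded order.
\end{lemma}

\begin{proof}
Modulo its center, $D/M$ is a direct product of chief factors of $G_0$.
Each has a nonlinear irreducible character that extends to $G_0$, by
the proof of Lemma~\ref{few}. Partial products of these extensions are
irreducible and have distinct degrees, so the number of chief factors
is bounded. None has bounded order, since $G_0$ has no nonabelian
quotient of bounded order. Now apply Lemma~\ref{few}.
\end{proof}

Under Hypothesis A we now replace $G_0$ by the kernel of its action on
the components of $D/M$. This preserves $D$, $M$ and the conclusions of
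Proposition~\ref{G0}.

\begin{lemma}\label{topB}
Under Hypothesis B, $D/M$ is quasisimple and its simple quotient $T$ is
of Lie type. Moreover $\log|T|\leq C\log|S|$, the ratio $Q/\beta(T)$ is
small, and the parameters of $T$ satisfy $n_T\leq Cn$ and
$q_T^{\sqrt{n_T}}\geq q^{c\sqrt n}$.
\end{lemma}

\begin{proof}
Since $G_0$ has large degrees, $D\neq1$. Let $D/M_1\cong T^m$ be a
chief factor of $G_0$, and let $R$ be its centralizer in $G_0$. As
$b(T)^m\leq b(G_0)$, Lemma~\ref{abelian} gives
$m\log|T|\leq C\log|S|$. The group $G_0/RD$ is an abelian subgroup of
$\Out(T)\wr S_m$ that is transitive on the $m$ factors. So its order is
at most $m|\Out(T)|$, which is small.

Thus each nontrivial degree of $T$ is $\sim$ a nontrivial degree of
$L$, and in particular is at least $q^{n/2}$. An alternating group has
a nontrivial degree at most $C\log|T|$, so $T$ is of Lie type. We have
$n_T\log q_T\geq cn\log q$ and $n_T^2\log q_T\leq Cn^2\log q$. These
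give the assertions on the parameters. By~\eqref{est},
$b(T)/\beta(T)$ is small.

Take $\chi\in\Irr(G_0)$ with $\chi(1)\sim Q$, and $\theta\in\Irr(R)$
under $\chi$. Then $\chi(1)/\theta(1)$ divides $|G_0:R|$ and has small
$p'$-part. So it is at most $|T|_p^m$ times a small number.
Lemma~\ref{beta}, applied to $RD$, gives
$b(G_0)\geq\theta(1)\beta(T)^m$. Hence $\beta(T)/|T|_p$ is small.

By \cite{Michler,Willems}, $T$ has a character $\psi$ of $p$-defect
zero. Its degree is large and has small $p'$-part, so $\psi(1)\sim Q$
by Lemma~\ref{top}(i). Thus $Q/\beta(T)$ is small. This applies to
every simple quotient of $D$. Since $b(D)/Q$ is small, there is only
one.
\end{proof}

Suppose from now on that $M\neq1$, and let $V=M/K$ be a chief factor of
$G_0$.

\begin{lemma}\label{noncentral}
The group $V$ is abelian and is not centralized by $D$.
\end{lemma}

\begin{proof}
Suppose that $V$ is nonabelian. Its number of simple factors is small,
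by Lemma~\ref{few} or because it is at most $\log_2b(G_0)$. So all
constituents of the permutation character of $G_0$ on these factors are
linear, and $D$ normalizes each factor. Since $D$ is perfect and outer
automorphism groups of simple groups are solvable, $D/K\cong V\times
D/M$. This is semisimple, contrary to the choice of $M$. If $V$ is
central in $D/K$, then $D/K$ is again semisimple.
\end{proof}

\section{Eliminating the abelian chief factors}\label{ab}

\begin{proposition}\label{semisimple}
The group $D$ is semisimple.
\end{proposition}

\begin{proof}[Proof under Hypothesis B]
Choose $\lambda\in\Irr(V)$ not fixed by $D$. Let $Z/M=Z(D/M)$ and
$\eta\in\Irr(Z|\lambda)$. Then $D_\eta\leq ZD_\lambda<D$, because $D/M$
is perfect. Lemmas~\ref{beta}, \ref{gain} and~\ref{topB} give
$b(D)\geq q^{c\sqrt n}\beta(T)$. Since $\sqrt n\log q\geq
c(\log|S|)^{1/4}$, the ratio $b(D)/Q$ is large, a contradiction.
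\end{proof}

\begin{proof}[Proof under Hypothesis A]
Let $V$ be an $r$-group. Let $L_1/M,\dots,L_j/M$ be the components of
$D/M$ that act nontrivially on $V$, with simple quotients $T_i$. Each
$L_i$ is normal in $G_0$. So the $L_i$-modules $V$ and $\Irr(V)$ have
no trivial composition factor, and all their composition factors have
unbounded order.

For a prime $s$ chosen below, take $\chi\in\Irr(G_0)$ such that
$b(G_0)/\chi(1)$, $\chi(1)_r$ and $\chi(1)_s$ are bounded. Let
$\mu\in\Irr(M)$ lie under $\chi$, and put
\[
\Lambda_0=\{\lambda\in\Irr(V):\mu\lambda=\mu\}.
\]
Then $|\Lambda_0|\leq[\mu_K,\mu_K]\leq\mu(1)_r^2$ is bounded.

\smallskip
\emph{Case 1: $T_1$ has characteristic $r$.} Take $s$ from
Lemma~\ref{index} for $T_1$. The index $|L_1:(L_1)_\mu|$ divides
$\chi(1)$, so $L_1$ fixes $\mu$. Thus $\Lambda_0$ is an
$L_1$-submodule, and $\Lambda_0=1$. It follows that $\mu$ is the only
$L_1$-invariant member of $\mu\Irr(V)$. As $L_1\unlhd G_0$, we get
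\[
(G_0)_{\mu\lambda}=(G_0)_\mu\cap(G_0)_\lambda
\qquad\text{for all }\lambda\in\Irr(V).
\]

Let $R=C_{G_0}(L_1/M)$, so that $T_1\cong RL_1/R\leq G_0/R\leq\Aut(T_1)$.
Choose $\lambda\neq1$ fixed by a Sylow $r$-subgroup $P$ of $L_1/M$. By
Lemma~\ref{split}, $\lambda$ extends to a character $\hat\lambda$ of
$R_\lambda$. Let $\eta\in\Irr(R|\mu)$ lie under $\chi$, and write
$\eta=\xi^R$ with $\xi\in\Irr(R_\mu|\mu)$. Let $\xi_0$ be an
irreducible constituent of the restriction of $\xi$ to
$R_{\mu\lambda}$. By the Clifford correspondence,
$\eta'=(\xi_0\hat\lambda)^R$ is irreducible, and
$\eta'(1)\geq\eta(1)$.

If $L_1$ fixed $\eta'$, we would have $L_1\leq R(G_0)_\lambda$. Since
$R$ centralizes $P$, every $L_1$-conjugate of $P$ would then fix
$\lambda$, and so would $L_1$. This is impossible. By Lemmas~\ref{beta}
and~\ref{gain},
\[
b(G_0)\geq b(RL_1)\geq\eta(1)\,|T_1|^c\beta(T_1).
\]
On the other hand, the length of the $L_1$-orbit of $\eta$ divides
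$\chi(1)$, so $L_1$ fixes $\eta$. Hence
\[
\chi(1)\leq\eta(1)\,b(\widetilde T_1)\,|\Out(T_1)|
\leq C\eta(1)\beta(T_1)\log|T_1|.
\]
So $b(G_0)/\chi(1)$ is unbounded, a contradiction.

\smallskip
\emph{Case 2: $T_1$ has characteristic other than $r$.} Let $s$ be that
characteristic. Put $R=C_{G_0}(V)$ and $Y=G_0/R$. Let $E$ be the image
of $D$ in $Y$, and let $Z=C_Y(E)$. Then $[Z,Y]\leq Z(E)$, which has
bounded order. So $Z$ is nilpotent, and it is an $r'$-group because
$O_r(Y)=1$. Also $Y/Z\leq\prod\Aut(T_i)$.

We first show that $|Y|=|V|^{o(1)}$. By \cite{LS}, the absolutely
irreducible constituents of the $L_1$-module $V$ have dimension at
least $\delta=|T_1|^c$. In particular $|V|\geq2^\delta$, so
$|T_1|=|V|^{o(1)}$. The centralizer in $Y$ of the image of $L_1$ acts
faithfully on the sum $U$ of the multiplicity spaces of this module,
and $|U|\leq|V|^{1/\delta}$. A nilpotent $r'$-subgroup of $\GL(U)$ has
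order at most $|U|^2$ \cite[Theorem 3.3]{MW}. This bounds $|Z|$. For
$i>1$ it also gives $|T_i|\leq|U|^C$, because $T_i$ has an abelian
$r'$-subgroup of order at least $|T_i|^c$, inside a torus or a root
subgroup. The assertion follows.

Next, $|C_V(g)|\leq|V|^{1-c}$ for $1\neq g\in Y$, because boundedly
many conjugates of $g$ generate a subgroup with no fixed points on $V$.
Indeed, if $g\in Z$ then $g$ has boundedly many conjugates, and they
generate a normal subgroup. If $g$ acts nontrivially on $T_i$, then by
\cite{GS} boundedly many $L_i$-conjugates of $g$ generate a group whose
derived subgroup is the image of $L_i$.

Let $\Omega$ be the set of $R$-orbits of the characters $\mu\lambda$
with $\lambda\in\Irr(V)$. The group $\Irr(V)$ acts transitively on
$\Omega$, with stabilizer $\Lambda\geq\Lambda_0$ say. The index
$|\Lambda:\Lambda_0|$ is a power of $r$ dividing $|R:R_\mu|$, and hence
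dividing $\chi(1)$. So $|\Omega|\geq|V|/C$. An element $g\in Y$ that
fixes a point of $\Omega$ acts on $\Omega$ as it does on
$\Irr(V)/\Lambda$, so it fixes at most $|C_V(g)|$ points. By the two
estimates above, the orbit of some $\mu\lambda$ has trivial stabilizer
in $Y$.

The group $R$ centralizes $L_1/M$, since $(R\cap L_1)/M$ is central in
the perfect group $L_1/M$. By Lemma~\ref{split}, $\lambda$ extends to a
character $\hat\lambda$ of $R$. Let $\eta\in\Irr(R|\mu)$ lie under
$\chi$. Then $\eta\hat\lambda$ induces irreducibly to $G_0$. The
resulting degree $|Y|\eta(1)$ is a multiple of $\chi(1)$ with unbounded
$s$-part. So $b(G_0)/\chi(1)$ is unbounded, a contradiction.
\end{proof}

\section{Identifying the simple factors}\label{ident}

Consider pairs $\Sigma$ consisting of a type from Table~\ref{tori} and
a positive integer $a$. Put $q=x^a$ for an indeterminate $x$, and let
$\mathcal P(\Sigma)$ be the set of polynomials $P_{\bT}(x^a)$. For
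split groups over a common field, the next lemma is close to a theorem
of Garge~\cite{Garge}.

\begin{table}[ht]
\caption{Coxeter tori and maximally split tori.}\label{tori}
\small
\begin{tabular}{lllll}
Type & $h$ & $|\bT_c^F|$ & $|\bT_0^F|$ & $\kappa$\\\hline
$A_m$ & $m+1$ & $(q^{m+1}-1)/(q-1)$ & $(q-1)^m$ & $h$\\
$B_m$ or $C_m$, $m\geq2$ & $2m$ & $q^m+1$ & $(q-1)^m$ & $h$\\
$D_m$, $m\geq4$ & $2m-2$ & $(q^{m-1}+1)(q+1)$ & $(q-1)^m$ & $h$\\
$G_2$ & $6$ & $\Phi_6$ & $(q-1)^2$ & $h$\\
$F_4$ & $12$ & $\Phi_{12}$ & $(q-1)^4$ & $h$\\
$E_6$ & $12$ & $\Phi_3\Phi_{12}$ & $(q-1)^6$ & $h$\\
$E_7$ & $18$ & $\Phi_2\Phi_{18}$ & $(q-1)^7$ & $h$\\
$E_8$ & $30$ & $\Phi_{30}$ & $(q-1)^8$ & $h$\\
${}^2A_{2m}$ & $4m+2$ & $(q^{2m+1}+1)/(q+1)$ & $(q^2-1)^m$ & $h/2$\\
${}^2A_{2m-1}$, $m\geq3$ & $4m-2$ & $q^{2m-1}+1$ & $(q^2-1)^{m-1}(q-1)$ & $h/2$\\
${}^2D_{m+1}$, $m\geq2$ & $2m+2$ & $q^{m+1}+1$ & $(q-1)^m(q+1)$ & $h/(2,m+1)$\\
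${}^3D_4$ & $12$ & $\Phi_{12}$ & $(q-1)(q^3-1)$ & $4$\\
${}^2E_6$ & $18$ & $\Phi_{18}$ & $(q-1)^2(q^2-1)^2$ & $9$\\
${}^2B_2$ & $8$ & $q^2-\sqrt2q+1$ & $q^2-1$ & $4$\\
${}^2G_2$ & $12$ & $q^2-\sqrt3q+1$ & $q^2-1$ & $6$\\
${}^2F_4$ & $24$ & $q^4-\sqrt2q^3+q^2-\sqrt2q+1$ & $(q^2-1)^2$ & $12$\\\hline
\end{tabular}
\end{table}

\begin{lemma}\label{toruslemma}
The product set $\mathcal P(\Sigma_1)\cdots\mathcal P(\Sigma_k)$
determines $\Sigma_1,\dots,\Sigma_k$ up to order.
\end{lemma}

\begin{proof}
Let $\nu_\xi$ be the order of vanishing at $\xi$. For a real linear
combination $y$ of the $\nu_\xi$, put
$\sigma_i(y)=\max y(\mathcal P(\Sigma_i))$. The product set determines
$\sigma=\sum\sigma_i$. We show by induction on $k$ that $\sigma$
determines the $\Sigma_i$.

Let $E=\max a_ih_i$. It is the largest order of a root of unity $\xi$
with $\sigma(\nu_\xi)>0$. Put $\zeta=e^{2\pi i/E}$. If $a_ih_i<E$, then
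$\sigma_i(y+\tau\nu_\zeta)$ does not depend on $\tau$. If $a_ih_i=E$,
its slope in $\tau$ jumps from $0$ to $1$ at
\[
\tau_i(y)=y(P_{\bT_c})-\max_{\bT\neq\bT_c}y(P_{\bT}).
\]
So the multiset of the $\tau_i(y)$ is determined for every $y$. For $y$
near $-\nu_1$ the maximum is attained at $\bT_0$, and
$\tau_i(y)=-y(u_i)$, where $u_i=|\bT_c^F|/|\bT_0^F|$ as a function of
$x$. Taking $y$ generic, we recover the multiset of the $u_i$ with
$a_ih_i=E$.

From $u_i$ we read off the multiplicity $m$ of its pole at $1$. We also
read off $\kappa=E/g$, where $g$ is the largest order of a root of
unity that is a pole. By Table~\ref{tori}, $(m,\kappa)$ determines the
type, except within the pairs
\[
(B_2,{}^3D_4),\quad(A_m,{}^2D_{m+1})\ (m\text{ odd}),\quad
({}^2A_8,{}^2E_6),\quad(B_6,E_6),\quad(G_2,{}^2D_3).
\]
In the first three pairs, only the first member has all its poles of
multiplicity $m$. In the fourth pair the zeros of $u_i$ differ. So all
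types are counted, apart from the division between $G_2$ and
${}^2D_3$. Both have $a=E/6$. Take $y=-\nu_\xi$ with $\xi^a$ of order
$3$. Then $\tau_i(y)$ is $-1$ for $G_2$ and $0$ for ${}^2D_3$, which
settles the division.

We have found all $\Sigma_i$ with $a_ih_i=E$. Subtract their $\sigma_i$
from $\sigma$ and continue.
\end{proof}

The last part of the next proof adapts Artin's method for comparing
orders of simple groups (see~\cite{KLST}).

\begin{proposition}\label{TS}
Under Hypothesis B, $D$ is quasisimple with $D/Z(D)\cong S$. Moreover
$\chi(1)/\phi(1)$ is small whenever $\chi\in\Irr(G)$ lies over
$\phi\in\Irr(D)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{topB} and Proposition~\ref{semisimple}, $D$ is
quasisimple with quotient $T$. Put $B=C_G(D)$. Lemma~\ref{beta} gives
$b(B)\beta(T)\leq b(G)$, so $b(B)$ is small. So is
$|G:DB|\leq|\Out(T)|$. This proves the last assertion, and hence
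$\cd(D)\sim\cd(L)$. The Steinberg degree $Q_T$ is within a small factor
of $Q$, so $S$ and $T$ define the same notion of smallness.

Suppose that $S=\PSL_2(q)$. Then $T$ has bounded rank, and all its
nontrivial degrees are within a small factor of $Q_T$. So
$T=\PSL_2(q_T)$. Each of $q_T-1$, $q_T$, $q_T+1$ is one of $q-1$, $q$,
$q+1$ times a quotient of small integers. The ratios of these three
quotients are $1+O(q^{-1/2})$, so they equal $1$. Comparing differences
gives $q_T=q$.

Now let $S$ be of any other type. For $r\neq p$ the ratio $Q/|S|_r$ is
large. Since $Q_T$ is $\sim$ a degree of $L$, the group $T$ has
characteristic $p$. Then $Q_T\sim Q$ by Lemma~\ref{top}(i).

Put $E=h\log_pq\geq3$, and define $E_T$ likewise. The number
$\Phi_E^*(p)$ is large. Up to a small factor it divides a degree of
$S$: in bounded rank take $P_{\bT_0}(q)$, and otherwise take a
character of defect zero for one of its prime divisors. If $E>E_T$, it
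is prime to $|T|$, which is impossible. By symmetry $E=E_T$. In every
type $Q=p^{mE/2}$, where $m$ is the rank of the $BN$-pair. So $S$ and
$T$ have the same $m$.

Suppose that $m$ is bounded. Then $q$ and $q_T$ are fixed powers of a
large number $x$. If $\gamma P(x)\sim\gamma'P'(x)$ for two degrees,
then $\deg P=\deg P'$. Moreover $(P(x)/P'(x))^2=1+O(1/x)$ is a quotient
of small integers, so $P=P'$. Thus $D$ and $L$ have the same monic
degree polynomials in $x$. By Lemma~\ref{toruslemma}, $T\cong S$ up to
an exchange of $B_m$ and $C_m$.

Suppose that $m$ is unbounded, and let $j\geq E/2$. A character of
defect zero for a prime dividing $\Phi_j^*(p)$ has, in its degree
polynomial, the full power of the corresponding cyclotomic factor.
Since $\Phi_j^*(p)$ is large, $\Phi_j(p)$ has the same multiplicity in
the orders of $S$ and $T$. Let $E'$ be the second largest $j$ that
occurs. Then $E/(E-E')$ equals
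\[
m+1,\quad m+1,\quad m,\quad m-1,\quad m+\tfrac12,\quad m-\tfrac12
\]
for the types $A_m$, ${}^2D_{m+1}$, $B_m$ or $C_m$, $D_m$,
${}^2A_{2m}$, ${}^2A_{2m-1}$ respectively. The first two differ in the
multiplicity of $\Phi_{E/2}(p)$. So we reach the same conclusion.

Finally let $q$ be odd and $m\geq3$. Then $\PSp_{2m}(q)$ has a degree
$(q^m\pm1)/2$, while the nontrivial degrees of
$\mathrm{Spin}_{2m+1}(q)$ are at least $q^{2m-2}/C$ \cite{LS}. This
excludes the exchange.
\end{proof}

\section{Final step}\label{final}

\begin{proof}[Proof of Theorem~\ref{main1}]
If the first assertion fails for some $t$, there is a sequence of
groups satisfying Hypothesis A whose $i$th member violates it with
$C=i$. By Lemma~\ref{topA} and Proposition~\ref{semisimple}, $D$ is a
central product of boundedly many groups of Lie type of bounded rank.
Each is normal in $G_0$. Let $B=C_{G_0}(D)$. As $B'\leq Z(D)$, the
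group $B$ is nilpotent, so each of its degrees divides $b(B)$. Put
$y_0=|G_0:DB|\,b(B)$. Every degree of $G_0$ has the form $\phi(1)y$,
with $\phi\in\Irr(D)$ and $y\mid y_0$.

Let $\gamma\in\Irr(B)$ have degree $b(B)$. For each component, with
simple quotient $T$, choose a character $\theta$ of the maximally split
torus that agrees with the central character of $\gamma$ on the center.
Most such $\theta$ are in general position and have order at least
$q_T^c$. For these, the principal series character attached to $\theta$
is irreducible of degree at least $Q_T$. Field automorphisms raise
$\theta$ to powers of the characteristic, and conjugacy under the Weyl
group identifies only boundedly many of these. So this character has
bounded stabilizer in $\Out(T)$.

The product of these characters with $\gamma$ is an irreducible
character of $DB$ with bounded stabilizer in $G_0/DB$. Hence
$b(G_0)\geq b(D)y_0/C$. Comparing with the degree provided for a prime
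$r$, we see that $(y_0)_r$ is bounded independently of $r$. So $y_0$ is
bounded. By Lemma~\ref{abelian}, $B$ has a characteristic abelian
subgroup $A$ of bounded index. Then $DA$ is normal of bounded index in
$G$, a contradiction.

Conversely, let $G$ have a subgroup as in the theorem. The facts in
Section~\ref{lie} bound $|\cd(G)|$, and show that $b(G)$ is at most a
bounded multiple of the product of the Steinberg degrees. Given primes
$r$ and $s$, choose a character of each simple factor as follows. If
the factor has bounded order, take the trivial character. Otherwise, if
its characteristic is neither $r$ nor $s$, take the Steinberg
character. In the remaining case take a degree $P_{\bT}(q)$ with
bounded $r$-part and $s$-part. Any irreducible character of $G$ over
the product has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Take counterexamples with $n$ fixed and $q\to\infty$, and let $p$ be
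the characteristic. Hypothesis A holds by the converse part of
Theorem~\ref{main1}. By the proof of that theorem, $\cd(G)\sim\cd(D)$
and the degrees of $G/D$ are bounded. All nonlinear degrees of $H$ are
unbounded, so $D=G'$. Each degree of $D$ has the form $\gamma P(q)$,
with $\gamma$ constant and with every nonzero root of $P$ of modulus
$1$. If the $p'$-part of the degree is bounded, then $P$ is a monomial.

Let $T$ be a simple quotient of $D$. The Steinberg degree of $H$ is a
power of $p$ within a bounded factor of $b(G)$. So $\widetilde T$ has a
$p$-power degree at least $Q_T/C$. Suppose that the characteristic of
$T$ is not $p$. As $|T|_p\leq Cq_T^{n_T}$, we get $T=\PSL_2(q_T)$, and
$q_T+\epsilon$ has bounded $p'$-part for some $\epsilon=\pm1$. Thus
$q_T+\epsilon=\gamma q^a$ with $\gamma$ and $a\geq1$ constant. Now
$\gamma q^a-\epsilon$ and $\gamma q^a-2\epsilon$ are both degrees of
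$T$. The condition on roots gives $\gamma=1$ and $\gamma=2$, which is
absurd.

So $T$ has characteristic $p$, and $Q_T$ is a constant times a power of
$q$. Hence there is a root $x=q^{1/A}$, with $A$ a constant integer,
such that each $T$ has $q_T=\gamma x^a$ for constants $\gamma>0$ and
$a\in\mathbb N$. The condition on roots, applied to the degree
$P_{\bT_0}(q_T)$, gives $\gamma=1$. Thus $G$ and $H$ have the same set
of monic degree polynomials in $x$. For either group, the members of
maximal degree with nonzero constant term form the product of the sets
$\mathcal P(\Sigma)$ over its simple factors. Lemma~\ref{toruslemma}
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Take counterexamples with $|S|\to\infty$. If $\chi\in\Irr(H)$ lies over
$\phi\in\Irr(L)$, then $\chi(1)/\phi(1)\leq|\Out(S)|$, because $C_H(L)$
is abelian. So Hypothesis B holds, and Proposition~\ref{TS} gives a
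quasisimple $D\unlhd G$ with $D/Z(D)\cong S$. It also shows that
$\cd(G/D)$ is exactly the set of small degrees of $G$. Likewise
$\cd(H/L)$ is the set of small degrees of $H$. These two sets are
equal, and this contradiction proves the theorem.
\end{proof}

\end{document}
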